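\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\input xy
\xyoption{all}

\def\gbar{{\bar g}}
\def\n{{\mathcal N}}
\def\q{{\mathcal Q}}
\def\h{{\mathcal H}}
\def\OO{{\mathcal O}}
\def\p{{\mathbb P}}
\def\fc{{\mathfrak C}}
\def\ft{{\mathfrak t}}
\def\sv{{\mathsf v}}
\def\sw{{\mathsf w}}
\def\se{{\mathsf e}}
\def\sm{{\mathsf m}}
\def\sO{{\mathsf O}}
\def\sF{{\mathsf F}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RHom}{RHom}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Quasimaps to the moduli space of bundles]{On the intersection theory of quasimaps to the moduli space of bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an iterated residue formula for all intersections of Atiyah--Bott classes on the spaces of quasimaps from $\p^1$ to the moduli space of stable bundles on a curve, in every coprime rank and degree. The integrand is built from the periods of the Seiberg--Witten curve. For constant quasimaps we recover the formulas of Thaddeus and of Jeffrey--Kirwan.
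\end{abstract}

\maketitle

We evaluate the tautological intersection numbers on the spaces of rational curves, of any degree, in the moduli space of stable bundles over a curve $C$. These numbers are also Donaldson invariants of $C\times\p^1$. In degree zero they are known. Thaddeus \cite{T}, Donaldson \cite{D1} and Zagier \cite{Z} expressed them in rank $2$ through Bernoulli numbers, and Marian and Oprea \cite{MO1} derived that answer from a Quot scheme. Witten's formulas \cite{W} in higher rank were proved by Jeffrey and Kirwan \cite{JK}; see also \cite{Me,MO2,TW}. In positive degree, Mu\~noz \cite{Mu} found the rank $2$ quantum cohomology ring, and Lozano and Mari\~no \cite{LM} obtained the rank $2$ numbers from the $u$-plane integral. In higher rank there are the physical predictions of \cite{MM}, Mochizuki's reduction to Hilbert schemes \cite{Mo}, and partial results on the rank $3$ Floer ring \cite{DX,DIS}, but we know of no closed formula. We prove one for all ranks and degrees.

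Fix a smooth complex projective curve $C$ of genus $g\geq2$ and coprime integers $r\geq2$ and $d$, and put $\gbar=g-1$. Let $\n$ be the moduli space of stable bundles of rank $r$ with a fixed determinant of degree $d$. A {\it quasimap} of degree $k$ is a torsion free sheaf $\mathcal E$ on $C\times\p^1$, taken up to twists from $\p^1$, whose restriction to a general fiber $C$ lies in $\n$, and for which $rc_2-\frac{r-1}{2}c_1^2=k$. These are the stable sheaves for a polarization making $C$ small \cite[\S4.C, \S5.3]{HL}. They form a projective scheme $\q_k$ with a virtual class \cite{Mo} of dimension $\dim\n+2k$. Bogomolov's inequality and its equality case give $\q_k=\emptyset$ for $k<0$ and $\q_0=\n$. Let $\mathcal E_0$ be the universal sheaf restricted to $C\times\{0\}$. In a symplectic basis $1,\delta_1,\ldots,\delta_{2g},\omega$ of $H^\star(C)$ we write
\begin{equation}\label{classes}
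c_j\big(\mathcal E_0\otimes(\det\mathcal E_0)^{-1/r}\big)=a_j+\sum_l b_j^l\,\delta_l+f_j\,\omega,\qquad 2\leq j\leq r.
\end{equation}
For $r=2$, the classes of \cite{T,MO1} are $\alpha=2f_2$ and $\beta=-4a_2$.

The answer involves the Seiberg--Witten curve \cite{SW,MM}
$$y+\frac Qy=P(x),\qquad Q=(-q)^r,\qquad P(x)=\prod_{i=1}^r(x-z_i)=x^r+\sum_{j=2}^r(-1)^ju_jx^{r-j}.$$
Everything is expanded in powers of $q$. We take the root $y=P-Q/P-\cdots$, and set
$$w=y-Q/y,\qquad S(x)=\int\log y\,dx=rx\log x-rx+O(1/x).$$
The periods are
$$X_i=\Res_{x=z_i}x\,\frac{dy}y,\qquad \sigma_i=\Res_{x=z_i}\big(S-(x-X_i)\log y\big)\frac{dy}y .$$
Up to terms $O(Q)$ whose coefficients are rational in $z$, we have
$$X_i=z_i,\qquad 2\sigma_i=\sum_{j\neq i}(X_i-X_j)\big(\log(z_i-z_j)^2-2\big).$$
We use the same logarithm for $(i,j)$ and $(j,i)$; then $\sum X_i=\sum\sigma_i=0$ by Lemma \ref{periods}. We regard $u$ and $\sigma$ as functions of $X$. Determinants of derivatives are taken in the basis $\partial_i-\partial_{i+1}$. For $n\in\mathbb Z^r/\mathbb Z(1,\ldots,1)$, put
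$$W_n=\sum_jt_ju_j+2\sum_in_i\sigma_i,\qquad \xi^\nu=(-q)^{-r\,n\cdot\nu}\exp\Big(\sum_i\nu_i\frac{\partial W_n}{\partial X_i}\Big),\qquad \Delta=\det\frac{\partial u}{\partial X}.$$
Here $t_2\in\mathbb C^\star$, and $t_3,\ldots,t_r$ are formal.

An oriented edge $e=(i,j)$ on the vertices $1,\ldots,r$ is identified with the root $\epsilon_i-\epsilon_j$, and we write $X_e=X_i-X_j$. List the edges in any order in which those with $n_i=n_j$ come first. An ordered spanning tree $T=(e_1,\ldots,e_{r-1})$ is {\it $n$-admissible} if each $e_l$ is the last edge of the list whose ends are connected by $e_1,\ldots,e_l$. There are $(r-1)!$ such trees, the no broken circuit bases used by Szenes \cite{Sz}. Orient their edges arbitrarily. Let $\Res_T$ be the residue at $X_{e_1}=0$, followed by the residue at $X_{e_2}=0$, and so on. Set
$$K_T=\frac{\xi^{\nu_T}}{\prod_{e\in T}(1-\xi^e)},\qquad \nu_T=\sum_{e\in T}\Big\{-\frac{s_ed}r\Big\}\,e,$$
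where $\{\ \}$ is the fractional part and $s_e$ counts the vertices on the side of $i$ when $e=(i,j)$ is cut.

Finally, let $\mathsf A$ be the abelian variety of $r$-tuples of degree $0$ line bundles with trivial product. Let $\zeta_i\in H^1(\mathsf A)\otimes H^1(C)$ be the mixed component of the Chern class of the $i$th bundle. For a polynomial $\mathsf R(a,b)$, put
$$H_n=\int_{\mathsf A}\mathsf R(u,b)\exp\Big(\frac12\int_C\partial^2W_n(\zeta,\zeta)\Big),\qquad\text{with}\quad\sum_lb_j^l\delta_l=\sum_i\frac{\partial u_j}{\partial X_i}\zeta_i.$$
If $\mathsf R$ contains no odd classes, this is $H_n=\mathsf R(u)\det(-\partial^2W_n)^g$.

\begin{theorem}\label{main}
For all $g\geq2$, all coprime $r\geq 2$ and $d$, and every polynomial $\mathsf R$,
$$\sum_{k\geq0}q^k\int_{[\q_k]^{vir}}\mathsf R(a,b)\exp\Big(\sum_jt_jf_j\Big)=\frac{(-1)^{\gbar\binom r2}}{r!}\sum_n(-1)^{\gbar(r-1)\sum n_i}\sum_T\Res_T\frac{K_T\,H_n}{\Delta^{2\gbar}},$$
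where $T$ runs over the $n$-admissible trees.
\end{theorem}

The term indexed by $n$ is divisible by $q^{\max n_i-\min n_i}$, so each degree is a finite sum. At $q=0$ only $n=0$ survives and $\Delta$ is the Vandermonde determinant. This is the Jeffrey--Kirwan formula, and for $r=2$ it is the theorem of \cite{MO1}. As a further example, take $r=2$ and $X=X_1-X_2$. Then $u_2=-X^2/4-2q^2/X^2-\cdots$, and the coefficient of $q$ reads
$$\int_{[\q_1]^{vir}}\mathsf R(a_2)e^{f_2}=\Res_{X=0}\mathsf R(-X^2/4)\,(2-8/X)^g\,e^{X/2}X^{-2g}.$$
In genus $2$ the theorem gives $\int\alpha^{3+2k}=4,\,64,\,1024$ for $k=0,1,2$, in agreement with the quantum relation $\alpha^4=16q\alpha^2$ of \cite{D2}. Since $\n$ is Fano of index $2$, the wall-crossing results of \cite{Zh,Nes} suggest that quasimaps and stable maps give the same numbers in all ranks. That comparison is neither proved nor used here.

Our method is to show that both sides solve the same linear equations, whose solution is unique up to scale. The equations come from the Hecke correspondence below. They are a form, for moduli of bundles, of the familiar relations produced by Seidel's shift operators. Most of the work lies in checking them for the residues.

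\begin{center}
$\xymatrix{\mathfrak F_{\sv,\sw}\ar[d]&\mathcal Z\ar[l]\ar[d]\ar@{=}[r]&\mathcal Z'\ar[r]\ar[d]&\mathfrak F_{\sw,\sv}\ar[d]\\ \fc&\q_k\ar[l]_{ev}&\q_{k-\kappa(\sv)}\ar[r]^{ev}&\fc}$
\end{center}

We describe the objects in this diagram.
\begin{itemize}
\item $\fc_\sv$ is the smooth stack of coherent sheaves on $C$ of type $\sv=(\text{rank},\text{degree})$, and $\h_\sv$ is its cohomology, graded by complex degree. We omit the index for the type $(r,d)$, and put $\kappa(s,m)=rm-ds$. In positive rank, $\h_\sv$ is freely generated by the positive degree K\"unneth components of the Chern classes of the universal sheaf \cite{He}.

\item $\mathfrak F_{\sv,\sw}$ is the smooth stack of sequences $0\to E'\to E\to E''\to0$ with $E',E''$ of types $\sv,\sw$. It is proper over $\fc_{\sv+\sw}$, with relative tangent complex $\RHom(E',E'')$. Pulling back and pushing forward defines the associative Hall product $\star:\h_\sv\otimes\h_\sw\to\h_{\sv+\sw}$, as in \cite{KS}. It changes degrees by $-\chi(\sv,\sw)$.

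\item We replace $\q_k$ by the $\mu_r$-gerbe of sheaves with fixed determinant, keeping the normalization of the integrals. Then $ev(\mathcal E)=\mathcal E_0$ is a morphism, and $c_1(\mathcal E_0)=d\omega$.

\item $\mathcal Z$ and $\mathcal Z'$ are the fiber products, for $\sv+\sw=(r,d)$. Given $\mathcal E$ and a quotient $E''$ of $\mathcal E_0$, the kernel $\mathcal E'$ of $\mathcal E\to E''$ is a quasimap of degree $k-\kappa(\sv)$. It comes with a sequence $0\to E''\to\mathcal E'_0\to E'\to0$. The construction works in families, and performing it twice gives $\mathcal E(-1)$. Hence $\mathcal Z=\mathcal Z'$. The two virtual tangent bundles agree in $K$-theory, because
$$\RHom(\mathcal E',\mathcal E')=\RHom(\mathcal E,\mathcal E)-\RHom(E',E'')+\RHom(E'',E').$$
On a projective scheme the virtual class depends only on this $K$-class \cite{Si}, so the two virtual classes agree.
\end{itemize}

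For $\phi\in\h_\sv$ and $\psi\in\h_\sw$ with $\sv+\sw=(r,d)$, define
$$[\phi,\psi]=\phi\star\psi-(\pm)\,q^{\kappa(\sv)}\,\psi\star\phi,$$
with the Koszul sign. A linear map $\tau:\h\to\mathbb C[q]$, extended linearly over $\mathbb C[q^{\pm1}]$, will be called a {\it trace} if
\begin{itemize}
\item[(i)] it kills the ideal generated by the components of $c_1(E)-d\omega$;
\item[(ii)] it lowers degrees by $\dim\n$, where $\deg q=2$;
\item[(iii)] it kills all $[\phi,\psi]$.
\end{itemize}
The diagram shows that $D\mapsto\sum_kq^k\int_{[\q_k]^{vir}}ev^\star D$ is a trace.

Traces are unique up to scale. To see this, we recall why, in any positive rank, a class vanishing on the semistable locus is a sum of products whose first factor has larger slope; compare \cite{EK,FR}. Order the Harder--Narasimhan strata compatibly with their polygons. Suppose a class vanishes on the union $U$ of the strata preceding $\Sigma$. On $U\cup\Sigma$ it is pushed forward from $\Sigma$. The cohomology of $\Sigma$ is that of a product of semistable stacks, so it lifts to the corresponding product of the $\fc_\sv$ \cite{AB}. The Hall product of a lift agrees with our class on $U\cup\Sigma$. We subtract it and continue; this ends because the codimensions tend to infinity.

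Now the semistable locus of $\fc$ has cohomology $H^\star(\n)\otimes H^\star(J\times B\mathbb C^\star)$, where $J$ is the Jacobian. So modulo the ideal in (i), a class vanishing on $\n$ is a sum of products with $\kappa(\sv)>0$, and (iii) lowers its degree. A trace is therefore determined by its value on the top class of $\n$.

We next make (iii) explicit, using two formal properties. The first is
\begin{equation}\label{cyclic}
[\phi_1\star\phi_2,\psi]=[\phi_1,\phi_2\star\psi]\pm q^{\kappa(\sv_1)}[\phi_2,\psi\star\phi_1].
\end{equation}
The second is the projection formula: $\star$ is linear over $\h_{\sv+\sw}$. Since $\text{ch}\,E''=\text{ch}\,E-\text{ch}\,E'$, when $\sw$ has positive rank we can write $[\phi,\psi]$ as an $\h$-linear combination of classes $[\phi',1]$ with $\deg\phi'\leq\deg\phi+\deg\psi$.

We write $Bx$ for the twist of $B$ by a line with Chern class $x$. We write $\se(A,B)$ for the Euler class of $\RHom(A,B)$, expanded at $x=\infty$, and $[\ ]_{-1}$ for the coefficient of $x^{-1}$. The virtual projective bundle of nonzero maps $A\to B$ pushes $h(x)$ forward to $[h/\se(A,Bx)]_{-1}$.

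Consider first $\sv=(0,1)$, so that $\fc_\sv=C\times B\mathbb C^\star$. Let $Y(x)=\sum_j(-1)^jc_j(E)x^{r-j}$, with coefficients in $\h\otimes H^\star(C)$. For $h\in H^\star(C)[x]$, the projective bundle formula gives
$$1\star h=\int_C\big[h/Y(x)\big]_{-1},\qquad h\star1=(-1)^{r-1}\int_C\big[h\,Y(x+K_C)\big]_{-1}.$$
The classes $[h,1]$ thus generate the ideal $I_0$ which expresses that
\begin{equation}\label{torsion}
Y(x+K_C)+Q/Y(x)\ \text{ is a polynomial in }x.
\end{equation}
This is a version of Nekrasov's $qq$-character equation \cite{Nek}. It eliminates the $c_j(E)$ with $j>r$. The quotient of $\h[q]$ by $I_0$ and by the ideal in (i) is therefore $\mathbb D[q]$, where $\mathbb D$ is the free algebra on the classes \eqref{classes}. Complete flags cover $\fc_{(0,\ell)}$ with degree $\ell!$, so $\h_{(0,\ell)}$ is spanned by products of length one classes. By \eqref{cyclic}, $I_0$ contains all commutators with $\sv$ of rank $0$.

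Now let $\sv=(1,m)$ and $\kappa=\kappa(\sv)$. Let $L$ be the Poincar\'e bundle of degree $m$ on $J\times C$, trivial along a point $o\in C$. For $h\in H^\star(J)[x]$ set
$$\hat h=\int_J\big[h/\se(F,Lx)\big]_{-1}\in\h_\sv,$$
where $F$ is the universal sheaf. This is the pushforward of $h$ from the space of nonzero maps $F\to L$. It restricts to $h$ on the open substack $J\times B\mathbb C^\star$ of line bundles. We claim that
\begin{equation}\label{right}
1\star\hat h=\int_J\big[h/V\big]_{-1},\qquad V=\se(E,Lx).
\end{equation}
Indeed, the space of diagrams $E\twoheadrightarrow F\to L$ maps properly to the space of nonzero maps $E\to L$, isomorphically over the smooth locus of surjections. The maps with image $L(-Z)$ have codimension $(r-1)\deg Z$, so the surjections are dense. Hence one virtual class pushes forward to the other.

To find $\hat h\star1$, we apply virtual localization \cite{GP} to the scheme of subsheaves of type $\sv$ in $E\oplus Lx$. The total pushforward of $1$ is a polynomial in $x$. One fixed locus consists of the subsheaves $F\subset E$, with normal class $\se(F,Lx)$. The others consist of the sums $G\oplus L(-Z)$, where $G\subset E$ is torsion of length $\ell$ and $Z$ lies in the symmetric product $C^{(\ell)}$. Thus
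$$\hat h\star1=-\sum_{\ell\geq0}\int_{J\times C^{(\ell)}}\Big[\frac{h}{\se(L(-Z)x,E)}\,\big(\phi_\ell\star1\big)\Big]_{-1},\qquad\phi_\ell=\frac{\se(L(-Z)x,G)}{\se(G,L_Zx)}.$$
Modulo $I_0$ we may replace $\phi_\ell\star1$ by $q^{r\ell}\,1\star\phi_\ell$, which Lemma \ref{quot} evaluates. The result contains the Euler class of $C^{(\ell)}$, so in the other factors we may take $Z=\ell o$. Modulo $I_0$, the restriction of $Y$ to $o$ is the series $y$, formed with $u_j=a_j$. The sum over $\ell$ is then $\sum\chi(C^{(\ell)})(Q/y^2)^\ell=(w/y)^{2\gbar}$, and
$$\hat h\star1=-\int_J\big[h\,(w/y)^{2\gbar}/\se(Lx,E)\big]_{-1}.$$
Serre duality gives $1/\se(Lx,E)=(-1)^{\kappa+r\gbar}y^{2\gbar}V$. Writing $\Psi=w^{\gbar}V$, we obtain
\begin{equation}\label{baxter}
[\hat h,1]=\pm\int_J\Big[h\,w^{\gbar}\big(\Psi+(-1)^{r\gbar}(-q)^\kappa\Psi^{-1}\big)\Big]_{-1}\quad\text{in }\mathbb D[q^{\pm1}].
\end{equation}

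We identify $\Psi$. Normalize $E$ as in \eqref{classes}, and put $\lambda=c_1(L)-d\omega/r$. Let $\mathsf y$ and $\mathsf S$ be the series $y$ and $S$ formed with the full classes \eqref{classes} in place of the $u_j$. Since $K_C^2=0$, equation \eqref{torsion} is solved by
$$\log Y=\log\mathsf y-\tfrac12K_C\,\big(\log(w/y)\big)'.$$
Grothendieck--Riemann--Roch gives
$$V'/V=\int_C\log Y(x+\lambda-K_C/2)=\int_C\log\mathsf y(x+\lambda)-\gbar\,w'/w .$$
As $\Psi=x^\kappa(1+O(1/x))$, it follows that
\begin{equation}\label{psi}
\Psi=\exp\int_C\mathsf S(x+\lambda).
\end{equation}

The ideal generated by $I_0$ and the classes $[\hat h,1]$ contains all commutators. For $\sv$ of rank one we argue by induction on $\deg\phi+\deg\psi$, and may assume $\psi=1$. By the Harder--Narasimhan argument above, $\phi$ is the sum of a class $\hat h$ and of products $\theta\star\phi'$ with $\theta\in\h_{(0,1)}$. By \eqref{cyclic}, $[\theta\star\phi',1]$ equals $\pm q^r[\phi',1\star\theta]$ modulo $I_0$, and $\deg\phi'+\deg(1\star\theta)=\deg\phi-r$. This completes the induction. Formula \eqref{right} holds in every rank $s\geq2$, and for $m$ large it gives $1\star\hat h=1$ with a suitable $h$. Hence every class of rank $s$ is a sum of products of ranks $s-1$ and $1$, and \eqref{cyclic} finishes the argument.

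We conclude that {\it a map $\mathbb D\to\mathbb C[q]$ which satisfies {\rm(ii)} and kills all multiples of \eqref{baxter} is a trace}. We will show that the residues define such a map.

Let $\Lambda=\{\nu\in(\mathbb Z-d/r)^r:\sum\nu_i=0\}$. The fraction $K_T$ is the sum of $\xi^\nu$ over the points of $\Lambda$ in the cone spanned by $T$. Put $\mathsf X_i=X_i+\zeta_i+\nu_i\omega$. For $D\in\mathbb D$, let $D_\nu$ be obtained by substituting $u_j(\mathsf X)$ for the classes \eqref{classes}. Take $t_2=t$ and $t_3=\cdots=t_r=0$, and define
\begin{equation}\label{rho}
\rho_n(T)=\frac{(-1)^{\gbar(r-1)\sum n_i}}{\Delta^{2\gbar}}\sum_{\nu\in\Lambda\cap\,\text{cone}(T)}(-q)^{-r\,n\cdot\nu}\int_{\mathsf A}D_\nu\exp\Big(\int_CW_n(\mathsf X)\Big)\bigwedge_{e\in T}dX_e .
\end{equation}
The series is summed as a rational function of $\xi$, and is then expanded in $q$. We have
$$\int_CW_n(\mathsf X)=\nu\cdot\partial W_n+\frac12\int_C\partial^2W_n(\zeta,\zeta).$$
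So for $D=\mathsf R\exp(\sum_{j\geq3}t_jf_j)$, the form \eqref{rho} is the summand of the theorem. We write $\rho_n^+$ and $\rho_n^-$ for the same expression with $D$ replaced by
$$D\int_Jh\,w^{\gbar}\Psi\quad\text{and}\quad(-1)^{r\gbar}(-q)^\kappa D\int_Jh\,w^{\gbar}\Psi^{-1},$$
where $\Psi$ is given by \eqref{psi}. In each order in $q$ these are rational functions of $x$.

The substitution $X=z+O(Q)$ changes a top form by an exact form, so we may take the iterated residues in the variables $z$. We set $\rho(e_1,\ldots,e_{r-1})=0$ if the edges do not form a tree. Each of the forms above is then a {\it cocycle}: it is alternating, it is independent of the orientations, and
$$\sum_l(-1)^l\rho(e_0,\ldots,\widehat{e_l},\ldots,e_{r-1})=0.$$
Indeed, away from the walls, the corresponding signed sum of cones is a combination of cones containing lines, and these have generating function zero. No point of $\Lambda$ lies on a wall, since $r$ and $d$ are coprime.

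For a partition $\pi$ of $\{1,\ldots,r\}$, we write $e\in\pi$ if both ends of $e$ lie in one part. Let $\ft_\pi$ be the intersection of the diagonals $z_e=0$, $e\in\pi$. Its codimension is the {\it rank} of $\pi$. A {\it marking} chooses an edge $\sm\pi\in\pi$ for every $\pi$ of positive rank. For $\pi$ of rank $j$ and a list $\sO$ of $r-1-j$ edges, define a form on $\ft_\pi$ by
$$\Phi_\pi(\rho;\sO)=\sum_{\pi_1<\cdots<\pi_j=\pi}\Res_{\ft_{\pi_j}}\cdots\Res_{\ft_{\pi_1}}\rho(\sm\pi_1,\ldots,\sm\pi_j,\sO).$$
The sum is over complete flags, and residues are taken along orthogonal projections. For the partition with one part we obtain a number $\Phi(\rho)$.

A marking is {\it adapted} to $\pi^\circ$ if $\sm\pi\notin\pi^\circ$ whenever $\pi\not\leq\pi^\circ$. Let $\pi(n)$ be the partition by the values of $n$. Choosing the last edge of our list gives a marking $\sm_n$ adapted to $\pi(n)$. The flags which contribute for $\sm_n$ correspond to the admissible trees. Using $\sm_n$ for the term $n$, we set
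$$\tau_t(D)=\frac{(-1)^{\gbar\binom r2}}{r!}\sum_n\Phi(\rho_n).$$

We need to know how $\Phi$ depends on the marking. Change the marking at one partition $\pi$ of rank $j$, from $e$ to $e'$. Apply the cocycle relation to $(\sm\pi_1,\ldots,\sm\pi_{j-1},e,e',\sO)$. The terms omitting an edge of $\sO$ vanish, since they have $j+1$ edges in $\pi$. The term omitting $\sm\pi_l$ does not depend on $\pi_l$. Summing it over $\pi_l$, we obtain the sum of the double residues of
\begin{equation}\label{change}
\Phi_{\pi_{l-1}}(\rho;\sm\pi_{l+1},\ldots,\sm\pi_{j-1},e,e',\sO)
\end{equation}
along the diagonals through $\ft_{\pi_{l+1}}$. By the residue theorem, this sum is zero if \eqref{change} has no other polar divisor containing $\ft_{\pi_{l+1}}$.

In particular, the marking is irrelevant for $\Phi_\pi$ if $\rho$ has only diagonal poles near a general point of $\ft_\pi$. This applies in the following situation.
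\begin{itemize}
\item[(L)] Let $\pi\leq\pi(n)$ and $t\neq0$. Take a general point of $\ft_\pi$, and let $x$ be general, infinite, or equal to some $z_i$. Near this point, $\rho_n$ and $\rho_n^\pm$ have poles only on the diagonals, on $x=z_j$ and on $x=\infty$.
\end{itemize}
Any other pole would come from a factor $1-\xi^e$ with $e=(i,j)$ and $n_i=n_j$. Modulo $q$, we have $\xi^e=\Gamma(z_i)/\Gamma(z_j)$, where
$$\Gamma(z)=(x-z)^{\mp1}e^{-tz}\prod_l(z-z_l)^{2(n_i-n_l)}.$$
The first factor is omitted for $\rho_n$ or for $x=\infty$. At the points in question, the map $\Gamma$ to $\p^1$ is unramified and separates distinct parts. This proves (L).

Group the flags in $\Phi(\rho_n)$ by their last member $\pi\leq\pi(n)$. Then $\Phi(\rho_n)$ is a sum of iterated residues of forms $\Phi_\pi(\rho_n;\sO)$, where $\sO$ has no edge in $\pi(n)$. The same holds for $\rho_n^\pm$. The key Lemma \ref{poles} shows that these forms have poles only on the diagonals, on $x=z_j$ and on $x=\infty$, and that they are holomorphic at $t=0$. Hence $\tau_t$ is entire in $t$, and $\tau_t(D)=\tau_0(e^{tf_2}D)$. Give $z,x,q,t$ the degrees $1,1,2,-1$. Every $\xi^\nu$ then has degree zero. The integral over $\mathsf A$, the power of $\Delta$ and the residues together lower degrees by
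$$g(r-1)+\gbar r(r-1)-(r-1)=\dim\n .$$
So $\tau_0$ satisfies (ii).

It remains to prove, for $t\neq0$, that
\begin{equation}\label{goal}
\sum_n\Phi\big([\rho_n^+]_{-1}\big)+\sum_n\Phi\big([\rho_n^-]_{-1}\big)=0.
\end{equation}
Apply the residue theorem in $x$ to each of the forms $\Phi_\pi(\rho_n^\pm;\sO)$ above. By (L), the coefficient at infinity may be taken before $\Phi_\pi$. Again by (L), the residue at the common value of the $z_i$ in a part splits into the residues at the individual $z_i$, taken before $\Phi_\pi$. Therefore
$$\Phi\big([\rho_n^\pm]_{-1}\big)=\sum_i\Phi\big(\Res_{x=z_i}\rho_n^\pm\big),$$
with the marking $\sm_n$ throughout. Lemma \ref{neck} states that
$$\rho:=\Res_{x=z_i}\rho^+_n=-\Res_{x=z_i}\rho^-_{n+\epsilon_i}.$$
Thus \eqref{goal} follows if $\Phi(\rho)$ is the same for the markings $\sm_n$ and $\sm_{n+\epsilon_i}$.

Let $\pi^\circ$ be obtained from $\pi(n)$, or equally from $\pi(n+\epsilon_i)$, by making $i$ a part on its own. By (L), we may alter $\sm_n$ on the partitions below $\pi(n)$ so that it becomes adapted to $\pi^\circ$. The same is true of $\sm_{n+\epsilon_i}$. We pass between the two resulting markings one partition at a time, and examine \eqref{change}.

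If $\pi_{l+1}\leq\pi^\circ$, then (L) applies. Otherwise no edge displayed in \eqref{change} lies in $\pi^\circ$. In that case \eqref{change} is a sum of iterated residues of forms
$$\Phi_{\pi'}(\rho;\sO')=\Res_{x=z_i}\Phi_{\pi'}(\rho_n^+;\sO'),$$
where $\pi'\leq\pi^\circ$ and $\sO'$ has no edge in $\pi^\circ$. An edge of $\sO'$ lying in $\pi(n)$ has $i$ as an end, so its $\xi^e$ tends to $0$ or $\infty$ as $x\to z_i$. By Lemma \ref{poles}, these forms have only diagonal poles. Hence $\Phi(\rho)$ does not change, and \eqref{goal} is proved.

We have shown that $\tau_0$ is a trace. To fix the scale, take $q=0$, $t=1$, and let $D$ be the $\gbar$th power of the discriminant of $P$. Each of the $(r-1)!$ trees contributes $r^g$, so $\tau_1(D)=(-1)^{\gbar\binom r2}r^{\gbar}$. This is the value of $\int_\n e^{f_2}D$ given by \cite{JK}; see \cite[Theorem 1]{MO2}. The two traces therefore coincide. The theorem now follows from the four lemmas below.

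\begin{lemma}\label{quot}
We have $1\star\phi_\ell=c_\ell(TC^{(\ell)})/\se(E,L_Zx)$.
\end{lemma}

{\bf Proof.} Pull back to ordered divisors $Z=\sum o_k$. Then $L_Zx=\sum\OO_{o_k}x_k$ in $K$-theory, with $x_k-x$ nilpotent. We treat the $x_k$ as independent variables. Put
$$\varphi(s,c)=\frac{\se(L(-Z)x,\OO_cs)}{\se(E,\OO_cs)}=s^{1-r}\big(1+O(1/s)\big).$$
Since $TC^{(\ell)}=\text{Hom}(L(-Z),L_Z)$, the right side of the lemma is $\prod_k\varphi(x_k,o_k)$. Flags of length one quotients form a tower of projective bundles. So $\ell!$ times the left side is the coefficient of $(s_1\cdots s_\ell)^{-1}$ in
$$\int_{C^\ell}\prod_j\varphi(s_j,c_j)\prod_{i<j}\frac{s_j-s_i}{s_j-s_i+[c_i=c_j]}\prod_{j,k}\frac{x_k-s_j+[c_j=o_k]}{x_k-s_j},$$
expanded for $s_1\ll\cdots\ll s_\ell\ll x_k$. The brackets denote diagonal classes.

Move the $s_\ell$ contour outward. The residue at infinity does not depend on $c_\ell$, so it integrates to zero. The pole at $s_\ell=x_k$ sets $c_\ell=o_k$, and cancels the remaining factors of index $k$ in the last product. By induction the coefficient is
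$$(\ell-1)!\prod_k\varphi(x_k,o_k)\cdot\sum_k\prod_{k'\neq k}\Big(1+\frac{[o_k=o_{k'}]}{x_{k'}-x_k}\Big).$$
The last sum equals $\ell$, by the residue theorem applied to $\int_C\prod_k\big(1+[c=o_k]/(x_k-s)\big)$. \qed

\medskip

Call a series {\it regular along} $e=(i,j)$ if its coefficients are symmetric in $z_i,z_j$ and have no pole on $z_e=0$. They are then holomorphic functions of $u$ near a general point of this diagonal, so the derivatives $\partial/\partial u_l$ preserve regularity. Let $x_i(v)$ be the inverse of $P$ near $z_i$. For variables with $\eta\eta'=Q$, the constant term of $x_i(\eta+\eta')$ is $X_i$, and we write
$$x_i(\eta+\eta')=X_i+\sum_{m>0}\gamma_{i,m}(\eta^m+\eta'^m),\qquad S_i=(x-X_i)\log\eta-\sum_{m>0}\frac{\gamma_{i,m}}m(\eta^m-\eta'^m).$$

\begin{lemma}\label{periods}
Near $x=z_i$ we have $S=S_i+\sigma_i$, with $\eta=y$. Moreover, $\sum X_i=\sum\sigma_i=0$. If $n_i=n_j$, then $W_n$ is regular along $(i,j)$.
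\end{lemma}

{\bf Proof.} Both $S$ and $S_i$ have derivative $\log y$, and the definition of $\sigma_i$ extracts their difference. Since $\sum_ix_i(v)=0$, we have $\sum X_i=0$ and $\sum_i\gamma_{i,m}=0$. Hence $\sum\sigma_i=\sum_iS(x_i(v))$, up to the choice of logarithms.

Write $S=\sum_j(x-X_j)\log(x-z_j)+S_0$. The coefficients of $S_0=-rx+O(1/x)$ are rational. We have $\prod_j(x_i(v)-z_j)=v$ and $\prod_i(x_i(v)-z_j)=\pm v$. So the logarithmic terms cancel, up to multiples of $\pi\sqrt{-1}$, which our convention discards. What remains is $\sum_iS_0(x_i(v))$. This rational function of $v$ is constant and vanishes at infinity, so $\sum\sigma_i=0$.

For $k\neq i,j$, the periods $X_k$ and $\sigma_k$ are integrals of regular functions over a circle around $z_k$. They are therefore regular along $(i,j)$, and so are $X_i+X_j$ and $\sigma_i+\sigma_j$. \qed

\begin{lemma}\label{neck}
We have $\Res_{x=z_i}\rho_n^+=-\Res_{x=z_i}\rho^-_{n+\epsilon_i}$.
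\end{lemma}

{\bf Proof.} In the first residue we substitute $\eta=y$, so that $S=S_i+\sigma_i$. In the second we substitute $\eta'=y$, so that
$$-S=S_i-\sigma_i-(x-X_i)\log Q.$$
The last term contributes $(-q)^{-\kappa+r\nu_i}$ to $\Psi^{-1}$. This cancels the factor $(-q)^\kappa$, and the factor $(-q)^{-r\nu_i}$ coming from $n+\epsilon_i$. Up to sign, both integrands thus come from a single expression $\Omega$. It is formed as in \eqref{rho}, with the exponent $W_n+\sigma_i+S_i$ and the factor $(\eta-\eta')^{\gbar}dx$.

We claim that $\Omega$ is a power series in $\eta,\eta'$, times a monomial and $d\eta/\eta$. The equation $x=x_i(\eta+\eta')$ says that $\eta$ is a critical point of $S_i$. So the first derivatives of $S_i$ in $(x,X)$ are power series, apart from $\log\eta$. Each $\xi^e$ is therefore a unit times one of
$$1,\qquad Q^{\pm(m+1)},\qquad(\eta Q^m)^{\pm1},\qquad(\eta'Q^m)^{\pm1},\qquad m\geq0.$$
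In the first case the constant term of $\xi^e$ is not identically $1$. Hence $1/(1-\xi^e)$ is a power series.

The Hessian of $S_i$ is a power series plus a form of rank one divided by $\eta-\eta'$. A rank one form contributes to the exponent a quadratic expression in $2g$ odd classes, whose $(g+1)$st power vanishes. The pole at $\eta=\eta'$ thus has order at most $g$. It is cancelled by
$$(\eta-\eta')^{\gbar}dx=(\eta-\eta')^g\,x_i'(\eta+\eta')\,d\eta/\eta .$$
This proves the claim.

Write $\Omega=\sum c_{a,b}\,\eta^a\eta'^b\,d\eta/\eta$, up to a power of $q$. Its residue is $\sum c_{a,a}Q^a$ for $\eta=y$, and the negative of this for $\eta'=y$. In the second case $w=\eta'-\eta$, which gives a sign $(-1)^{\gbar}$. This sign cancels the signs $(-1)^{r\gbar}$ and $(-1)^{\gbar(r-1)}$ in $\rho^-_{n+\epsilon_i}$. \qed

\begin{lemma}\label{poles}
Let $\pi\leq\pi(n)$, and let $\rho$ be $\rho_n$ or $\rho_n^\pm$. Suppose that $z\in\ft_\pi$ lies on no further diagonal, that $x\neq z_j$ for all $j$, and that $\xi^e\neq1$ modulo $q$ for the edges of $\sO$ lying in $\pi(n)$. Then $\Phi_\pi(\rho;\sO)$ is holomorphic at $(z,x,t)$, for any $t\in\mathbb C$.
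\end{lemma}

{\bf Proof.} We work with germs at the given point, order by order in $q$ and in the formal parameters. We may take $D=\mathsf R\exp(\sum t_j'f_j)$ with $t'_j$ formal. Put
$$W=W_n+\sum t'_ju_j\pm S(x),\qquad p_i=\partial W/\partial X_i,$$
omitting $S$ for $\rho_n$. The function $W$ is regular along all $e\in\pi$. Modulo $q$, the differences $p_e$ for $e\in\pi$ vanish on $\ft_\pi$. We will write $\Phi_\pi$ as a sum of iterated residues of forms having only diagonal poles near the given point, which proves the lemma. It suffices to establish this identity at nearby general points, where each $p_e$ is $z_e$ times a unit modulo $q$, by (L).

Regard $p$ as an independent variable, to be specialized afterwards. Let $\phi(z,p)$ be holomorphic in $p$, with only diagonal poles in $z$. Call $\phi$ {\it good for} $\pi'$ if, for every $e\in\pi'$, its restriction to $p_e=0$ is regular along $e$. In the integral over $\mathsf A$, change the odd variables from $\zeta$ to $b$. This produces a factor $\Delta^{2g}$, and the Hessian becomes
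$$\partial_u^2W-\sum_ip_i\,\partial_u^2X_i .$$
The entries of this matrix are good for $\pi$. Hence, for a spanning forest $\sF$ of $\pi$,
$$\rho(\sF,\sO)=K(\sF;p)\,\phi(z,p)\,\Delta\,du .$$
Here $\phi$ is good for $\pi$, and $K(\sF;p)=\pm K_{(\sF,\sO)}$ is a cocycle in $\sF$, with at most simple poles on $p_e=0$, $e\in\sF$.

We first replace $K$ by the simpler cocycle $\det(\sF)/\prod_{e\in\sF}p_e$, in the manner of the Euler--Maclaurin formula of \cite{BV}. Choose a maximal $\pi'\leq\pi$ for which some $K(\sF)$ has a nonzero residue $\mu$ along $p_e=0$, $e\in\sF'$, where $\sF'\subset\sF$ spans $\pi'$. By maximality $\mu$ is holomorphic. By the cocycle relation it depends, up to orientation, only on the image of $\sF\setminus\sF'$ in the graph obtained by contracting $\pi'$, and it is a cocycle there. Extend $\mu$ by orthogonal projection. Subtract from $K$ the cocycle equal to $\pm\mu/\prod_{e\in\sF'}p_e$ on forests containing a spanning forest $\sF'$ of $\pi'$, and to zero on the others. This removes $\pi'$ and introduces only smaller partitions. Repeating, we write $K$ as a finite sum of such cocycles.

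For a numerical cocycle $K$, the combination $\sum K(\sm\pi_1,\ldots,\sm\pi_j)\Res_{\pi_\bullet}$ takes the value $K(\sF)$ on $\bigwedge_{e\in\sF}d\log z_e$. Indeed, the marking is irrelevant, and for a list ending with $\sF$ only one flag contributes. These forms span the top cohomology of the complement of the diagonals \cite{Ar}. Our decomposition of $K$ therefore expresses $\Phi_\pi$ as a sum of iterated residues of forms
$$\Theta_{\pi'}(\phi)=\sum_{\pi_1<\cdots<\pi_m=\pi'}\Res_{\pi_\bullet}\frac{\det(\sm\pi_1,\ldots,\sm\pi_m)}{p_{\sm\pi_1}\cdots p_{\sm\pi_m}}\,\phi\,\Delta\,du,$$
with $\pi'\leq\pi$ and $\phi$ good for $\pi'$. It remains to remove these denominators.

Suppose that $\phi=\sum p_iv_i$, where $v_B=\sum_{i\in B}v_i$ vanishes for every part $B$ of $\pi'$. Cramer's rule gives
$$\frac{\det(e_1,\ldots,e_m)}{p_{e_1}\cdots p_{e_m}}\,\phi=\sum_l\pm\frac{\det(e_1,\ldots,\widehat{e_l},\ldots,e_m,v)}{\prod_{l'\neq l}p_{e_{l'}}}.$$
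The terms with $l<m$ cancel when summed over $\pi_l$, as in \eqref{change}. We are left with
\begin{equation}\label{recursion}
\Theta_{\pi'}(\phi)=\sum_{\pi''}\pm\Res_{\ft_{\pi'}}\Theta_{\pi''}(v_B).
\end{equation}
Here $\pi''$ is obtained by splitting one part of $\pi'$ in two, and $B$ is one of the two pieces.

We claim that $\Theta_{\pi'}(\phi)=0$ if $m\geq1$ and $\phi=\phi(z)$ is regular along all edges of $\pi'$. Work near a general point of $\ft_{\pi'}$. The sums $X_B$ over the parts of $\pi'$ are holomorphic in $u$. Their differentials are independent, apart from the relation $\sum X_B=0$. On their level set, modulo $q$, the function $W$ has a nonzero quadratic term in $z$, hence a nonzero linear term in $u$. So there is a vector field $v$, holomorphic in $u$, with $v(X_B)=0$ and $v(W)=\phi$.

Apply \eqref{recursion} to $v_i=v(X_i)$. The new numerators $v(X_B)$ are regular along the edges of $\pi''$, so by induction we may assume that $\pi'$ has the single edge $(i,j)$. Then the contraction $\iota_v\,du$ is a nonzero constant times $v_i\Delta\bigwedge dX_B$, with one part $B$ omitted. Therefore $v_i\Delta$ is regular along $(i,j)$, and $v_i\Delta\,du$ has no residue. The claim follows.

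Now let $\phi$ be any function which is good for $\pi'$. Extend the $X_i$ to $\mathbb C^r$ equivariantly under translation, and all other functions invariantly. For each part $B$ of $\pi'$, put $\partial_B=\sum_{i\in B}\partial/\partial z_i$. Define a linear projection $p\mapsto\bar p$ onto the vectors constant on the parts by
$$\sum_i(p_i-\bar p_i)\,\partial_BX_i=0\quad\text{for all }B.$$
The matrix $\partial_BX_{B'}$ is regular along the edges of $\pi'$, and is invertible modulo $q$. So $\bar p$ is good. After specializing $p$ we have $\sum p_i\partial_BX_i=\partial_BW$. Thus $\bar p$, and with it $\phi(z,\bar p)$, becomes regular along all edges of $\pi'$. By the claim, $\phi(z,\bar p)$ contributes zero. For the remainder,
$$\phi(z,p)-\phi(z,\bar p)=\sum_ip_iv_i,\qquad v_i=\int_0^1d_p\phi\big(z,\bar p+s(p-\bar p)\big)(\epsilon_i-\bar\epsilon_i)\,ds .$$
The sums $v_B$ vanish for the parts of $\pi'$. For a part $B$ of a refinement $\pi''$, the function $v_B$ is good for $\pi''$. Indeed, if $e\in\pi''$ and $p_e=0$, then both the point and the direction of differentiation lie in the hyperplane $p_e=0$, and both are regular along $e$. So \eqref{recursion} lowers the rank of $\pi'$ and keeps the numerators good. When the rank reaches zero, no denominator $p_e$ is left. \qed

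\end{document}
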